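\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\II}{{\rm II}}
\newcommand{\III}{{\rm III}}

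\begin{document}

\title[The weak relative Dixmier property for group actions]{The weak relative Dixmier property for actions of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{46L10, 46L36, 46L40, 46L55}

\begin{abstract}
Let $N \subset M$ be von Neumann algebras with a faithful normal conditional expectation. We prove that $N \subset M \rtimes G$ has the weak relative Dixmier property for every continuous action of a locally compact group $G$ on $M$ that leaves $N$ globally invariant. We deduce that strictly outer actions of amenable locally compact groups on $\II_1$ factors have trivial bicentralizer, as conjectured by Houdayer and Marrakchi. The proof rests on a Lieb--Robinson estimate for a chain of copies of the group.
\end{abstract}

\maketitle

\section{Introduction}

An inclusion of von Neumann algebras $N \subset M$ has the \emph{weak relative Dixmier property} \cite{Po99} when
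$$\overline{\mathrm{conv}}^{\,w^*}\{ uxu^* \mid u \in \cU(N) \} \cap N' \neq \emptyset \quad \text{for all } x \in M.$$
The property can fail: for $M=\B(H)$ it characterizes the amenability of $N$ \cite{Sc63, Co76}. Say that $N \subset M$ is \emph{with expectation} if there is a faithful normal conditional expectation of $M$ onto $N$. For nonamenable $N$, the results closest to ours are the following.
\begin{itemize}
\item Marrakchi \cite{Ma19} proved the property for all inclusions with expectation, answering a question of Popa. When there is only an operator valued weight, Isono \cite{Is25} showed that the positive elements of bounded weight can still be averaged.
\item If $N \subset M$ is with expectation, the property holds for the inclusion of $N$ in the continuous core $c(M)=M \rtimes_{\sigma} \R$. By \cite{Ha87} and \cite{Ma25}, this statement is equivalent to Connes' bicentralizer conjecture when $N=M$ is a $\III_1$ factor, and to the relative bicentralizer conjecture in general. The first was proved by Houdayer and Marrakchi \cite{HM26}. The second was proved independently by OpenAI \cite{OAI26} for separable preduals and by Zhou \cite{Zh26} for $\sigma$-finite algebras.
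\end{itemize}

We show that the modular flow can be replaced by any action of any locally compact group. Given a continuous action $\alpha : G \curvearrowright N$, define $\pi_\alpha : N \to N \ovt L^\infty(G)$ by $\pi_\alpha(a)(g)=\alpha_g(a)$. We realize $N \rtimes_\alpha G$ as the subalgebra of $N \ovt \B(L^2(G))$ generated by $\pi_\alpha(N)$ and the right regular representation.

\begin{mainthm}
Let $N \subset M$ be an inclusion of von Neumann algebras with expectation and let $\alpha$ be a continuous action of a locally compact group $G$ on $N$. Then
$$\pi_\alpha(N) \subset M \ovt \B(L^2(G))$$
has the weak relative Dixmier property. In particular, if $\alpha$ extends to a continuous action on $M$, then $N \subset M \rtimes_\alpha G$ has the weak relative Dixmier property.
\end{mainthm}

The group need not be amenable or unimodular, and the action need not preserve a weight or commute with the expectation. The trivial group gives the theorem of \cite{Ma19}, and the modular flow gives the result on $N \subset c(M)$. Neither is used in the proof.

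Our application concerns the bicentralizer $\mathrm{B}(N,\alpha)$ of an action on a $\II_1$ factor, introduced in \cite{HM26}. It consists of the elements $x \in N$ such that $\|[x,w_i]\|_2 \to 0$ for every bounded net $(w_i)$ in $N$ with $\|\alpha_g(w_i)-w_i\|_2 \to 0$ uniformly on compact subsets of $G$. Houdayer and Marrakchi conjectured that it is trivial when $G$ is amenable and $\alpha$ is \emph{strictly outer}, that is, $N' \cap (N \rtimes_\alpha G)=\C$ (see \cite[Conjecture H]{HM26} and the discussion after it). This was known for discrete groups \cite{PSV20}, for groups with a compact open subgroup and for $\R$ \cite{HM26}; see also \cite{Ni26}.

\begin{maincor}
Let $\alpha$ be a strictly outer continuous action of an amenable locally compact group on a $\II_1$ factor $N$. Then $\mathrm{B}(N,\alpha)=\C$.
\end{maincor}

By \cite[Theorem F]{HM26}, an action of an amenable locally compact group on an amenable $\II_1$ factor has the Rokhlin property if and only if it is faithful and has trivial bicentralizer. So every strictly outer action of such a group on the hyperfinite $\II_1$ factor has the Rokhlin property. We do not address the uniqueness assertion of \cite[Conjecture H]{HM26}.

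As in \cite{Zh26}, we average with a Markov operator $x \mapsto \sum a_i^*xa_i$ whose coefficients lie in the small algebra. The obstacle is that it need not have an invariant normal state. Zhou overcomes this for the core by a recurrence argument, but recurrence already fails for random walks on $\R^3$. We proceed differently. After reducing to a Lie group of dimension $d$, we amplify the inclusion and build a Gibbs state on a chain of $n$ copies of $G$, depending on a small parameter $r$. The algebra $N$ sits at one end of the chain, and only the two terms of the Hamiltonian at the other end lie outside the amplified small algebra. A Lieb--Robinson estimate then gives a Markov generator that preserves the Gibbs state up to an error of order $r^{n-1}$. Returning to the original inclusion costs only $d \log(1/r)+O(1)$ in relative entropy, so it suffices to take $n$ much larger than $d$.

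\section{Inner UCP maps}

Let $N \subset M$ be an inclusion of von Neumann algebras. A UCP map on $M$ is \emph{$N$-inner} if it has the form $x \mapsto \sum_{i=1}^k a_i^*xa_i$ with $a_i \in N$. Let $\cI(N,M)$ be the closure of the set of these maps for pointwise weak$^*$ convergence. It is compact, convex and stable under composition. It also contains the maps given by infinite families with $\sum_i a_i^*a_i=1$: complete each finite subfamily $(a_i)_{i \in F}$ with $(1-\sum_{i \in F} a_i^*a_i)^{1/2}$.

\begin{df}
The inclusion $N \subset M$ has \emph{property} (I) if $\cI(N,M)$ contains a map with range in $N' \cap M$.
\end{df}

This is a version of the inner UCP-Dixmier property of \cite{Zh26}. It has the usual permanence properties (compare \cite{Ma19, Ma25}).

\begin{lem} \label{permanence}
Let $N \subset M$ be an inclusion of von Neumann algebras.
\begin{enumerate}[\rm (1)]
\item If $N \subset M$ has {\rm (I)}, then so do $N \subset P$ for every intermediate algebra $P$, $Nq \subset qMq$ for every projection $q \in N' \cap M$, and $eNe \subset eMe$ for every projection $e \in N$.
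\item If projections $q_i \in N' \cap M$ increase to $1$ and every $Nq_i \subset q_iMq_i$ has {\rm (I)}, then $N \subset M$ has {\rm (I)}. The same holds if $N$ is generated by an increasing net of subalgebras $N_i$ such that every $N_i \subset M$ has {\rm (I)}.
\item Suppose that $N$ is generated by a subalgebra $N_0$ and a continuous unitary representation $(u_g)$ of an amenable locally compact group that normalizes $N_0$. If $N_0 \subset M$ has {\rm (I)}, then so does $N \subset M$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $\Phi \in \cI(N,M)$ with range in $N' \cap M$. In the first two cases, restrict $\Phi$. In the third, choose partial isometries $v_i \in N$ such that $v_i^*v_i \leq e$ and $\sum v_iv_i^*$ is the central support of $e$ in $N$. The map $x \mapsto e\Phi(\sum v_ixv_i^*)e$ belongs to $\cI(eNe,eMe)$ and its range commutes with $eNe$.

(2) The algebra $Nq_i$ is isomorphic to a direct summand of $N$, so inner maps lift from $Nq_i$ to $N$. By compactness, there is $\Phi_i \in \cI(N,M)$ such that $q_i\Phi_i(x)q_i=\Phi_i(q_ixq_i)$ commutes with $N$ for all $x \in M$. Any cluster point of $(\Phi_i)$ has range in $N' \cap M$. For the second assertion, take a cluster point of maps with ranges in $N_i' \cap M$.

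(3) Let $\Psi \in \cI(N,M)$ be a cluster point of the maps $\int f_i(g)\Ad(u_g)\,dg$, where $(f_i)$ is a Reiter net. It maps $N_0' \cap M$ into $N' \cap M$. Compose it with the map given by (I) for $N_0$.
\end{proof}

To pass from inner maps to unitaries we use random sums and truncation, a device familiar from the noncommutative Khintchine inequalities \cite{HMu07}. Throughout, $(\epsilon_i)$ denotes a finite family of independent random variables, uniformly distributed on $\{\pm 1, \pm \ri\}$.

\begin{lem} \label{fourth}
Let $\tau$ be a tracial state on $N$ and let $b_1,\dots,b_k \in N$ satisfy $\sum b_i^*b_i \leq 1$ and $\sum b_ib_i^* \leq 2$. Put $w=\sum \epsilon_ib_i$. Then $\E \| w 1_{(R,\infty)}(|w|) \|_2^2 \leq 5R^{-2}$ for every $R>0$.
\end{lem}
\begin{proof}
Expanding gives $\E\,\tau(|w|^4) \leq \tau((\sum b_i^*b_i)^2)+\tau((\sum b_ib_i^*)^2) \leq 5$, and we have $t^2 \leq R^{-2}t^4$ for $t>R$.
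\end{proof}

For properly infinite $N$, the next theorem is essentially \cite[Theorem F]{Zh26}. We need it for every $N$. Let $\mathcal{C}$ be the convex hull of $\{\Ad(u) \mid u \in \cU(N)\}$.

\begin{thm} \label{unitaries}
Suppose that $N \subset M$ has {\rm (I)}. Then there is a net $(\Psi_i)$ in $\mathcal{C}$ such that $\|\omega \circ \Psi_i\| \to 0$ for every $\omega \in M_*$ that vanishes on $N' \cap M$. In particular, $N \subset M$ has the weak relative Dixmier property.
\end{thm}
\begin{proof}
Let $X \subset M_*$ be the annihilator of $N' \cap M$. A cluster point of such a net has range in $N' \cap M$, which gives the last assertion. The space $X$ is spanned by its hermitian elements and is stable under composition with $\mathcal{C}$, so finitely many functionals can be treated one after another. It is therefore enough to fix a hermitian $\omega_0 \in X$ with $\|\omega_0\| \leq 1$ and to show that $0$ is in the norm closure of $\Omega=\{\omega_0 \circ \Psi \mid \Psi \in \mathcal{C}\}$.

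Choose central projections $z_j \in N$ with sum $1$ such that each $Nz_j$ is properly infinite or has a faithful normal tracial state. Up to a small error in norm, $\omega_0$ is supported on a finite sum of the $z_j$. Averaging over signs turns it into $\sum_j \omega_0(z_j \cdot z_j)$, and these summands can be treated independently. By Lemma \ref{permanence}(1), we are left with two cases.

\emph{Case 1: $N$ is properly infinite.} By (I) and the Hahn--Banach theorem, for any $\varepsilon>0$ there is an inner UCP map $\Theta=\sum_{i=1}^k a_i^* \cdot a_i$ with $\|\omega_0 \circ \Theta\|<\varepsilon$. Take isometries $s_1,\dots,s_k \in N$ with $\sum s_is_i^*=1$. Let $F$ be the matrix algebra spanned by the $s_is_j^*$, and let $E_F \in \mathcal{C}$ be the average over a finite group of unitaries generating $F$. Every contraction in $F' \cap M$ has the form $\sum s_ixs_i^*$ with $\|x\| \leq 1$, and the isometry $v=\sum s_ia_i$ satisfies $v^*(\sum s_ixs_i^*)v=\Theta(x)$. Hence $\|\omega_0(v^*E_F(\cdot)v)\|<\varepsilon$. By the Wold decomposition, $v$ is a strong limit of unitaries of $N$, so the same inequality holds with a unitary in place of $v$.

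\emph{Case 2: $N$ has a faithful normal tracial state $\tau$.} For hermitian $\omega \in M_*$, write $|\omega|=\omega_++\omega_-$. The Cauchy--Schwarz inequality gives
\begin{equation} \label{CS}
|\omega(a^*xb)| \leq \|x\| \, |\omega|(a^*a)^{1/2} \, |\omega|(b^*b)^{1/2}.
\end{equation}
Let $\omega=\omega_0 \circ \Psi \in \Omega$ and write $|\omega|=\omega(v\,\cdot)$ with $\|v\| \leq 1$. For $b \in N_+$, Cauchy--Schwarz also gives $|\omega|(b)=\omega_0(\Psi(vb)) \leq |\omega_0|(\Psi(b^2))^{1/2}$. Since $\Psi|_N$ preserves $\tau$ and $|\omega_0|$ is normal, the quantity
$$\delta(R)=\sup \{ |\omega|(b) \mid \omega \in \Omega, \ b \in N, \ 0 \leq b \leq 4, \ \tau(b) \leq 7R^{-2} \}$$
tends to $0$ as $R \to \infty$.

By Dixmier's approximation theorem, some element of $\cI(N,M)$ restricts to the center valued trace on $N$. Following it by the map given by (I), we get $\Phi \in \cI(N,M)$ with range in $N' \cap M$ and $\tau \circ \Phi|_N=\tau$. Fix $\omega \in \Omega$ and $R \geq 1$. The Hahn--Banach theorem in $M_* \oplus N_*$ yields an inner UCP map $\Theta=\sum a_i^* \cdot a_i$ with
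$$\|\omega \circ \Theta\| \leq R^{-2} \quad \text{and} \quad \Big\| \sum a_ia_i^*-1 \Big\|_1 \leq R^{-2}.$$
Put $e=1_{[0,2]}(\sum a_ia_i^*)$, $w=\sum \epsilon_ia_i$ and $w'=ew1_{[0,R]}(|ew|)$. Then $\|w'\| \leq R$, $|w'|^2 \leq |w|^2$ and $\E(w^*xw)=\Theta(x)$. Since $t \leq 2(t-1)$ for $t \geq 2$, we have $\E\|(1-e)w\|_2^2 \leq 2R^{-2}$. Together with Lemma \ref{fourth} for $(ea_i)$, this gives
$$\E\|w-w'\|_2^2=\E(\|w\|_2^2-\|w'\|_2^2) \leq 7R^{-2}.$$
So $|\omega|$ is at most $\delta(R)$ on both $\E|w-w'|^2$ and $1-\E|w'|^2$.

Write $c=w'/R=u|c|$ with $u \in \cU(N)$ and put $c'=u(1-|c|^2)^{1/2}$. The elements $c \pm \ri c'$ are unitaries, so $\Psi(x)=\E(c^*xc+c'^*xc')$ defines an element of $\mathcal{C}$. By \eqref{CS},
\begin{align*}
\| \E\,\omega(c^* \cdot c)\| &\leq R^{-2}\big(\|\omega \circ \Theta\|+2\delta(R)^{1/2}\big), \\
\| \E\,\omega(c'^* \cdot c')\| &\leq |\omega|(\E|c'|^2) \leq (1-R^{-2})\|\omega\|+R^{-2}\delta(R).
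\end{align*}
Add these inequalities and take the infimum over $\omega$. As $\omega \circ \Psi \in \Omega$, we obtain
$$\inf_{\omega \in \Omega} \|\omega\| \leq R^{-2}+2\delta(R)^{1/2}+\delta(R).$$
Now let $R \to \infty$.
\end{proof}

\section{Gibbs states}

This section contains three estimates. The first is a Lieb--Robinson bound that depends only on the commutators of the terms of the Hamiltonian. Bounds of this kind are due to Pr\'emont-Schwarz, Hamma, Klich and Markopoulou \cite{PHKM10}.

\begin{lem} \label{LR}
Let $0<\mu \leq 1$ and let $h_0,\dots,h_l$ be bounded self-adjoint operators such that $[h_i,h_j]=0$ for $|i-j| \geq 2$ and $\|[h_j,h_{j+1}]\| \leq \mu^2/16$. Let $a$ be an operator that commutes with $h_j$ for $j \geq 2$, and suppose that $a$, $[h_0,a]$ and $[h_1,a]$ have norm at most $\kappa$. Put $H=\sum h_j$ and $a_t=e^{\ri tH}ae^{-\ri tH}$. Then
$$\|[h_j,a_t]\| \leq \kappa \mu^{j-1}e^{|t|} \quad \text{for all } j \text{ and all } t \in \R.$$
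\end{lem}
\begin{proof}
We may assume that $t \geq 0$. Put $h_j=0$ for $j \notin \{0,\dots,l\}$ and $c_j=[h_j,h_{j+1}]$. Then $[h_j,H]=c_j-c_{j-1}$, and $c_j$ commutes with $H_j=H-\sum_{k=j-1}^{j+2}h_k$. Therefore
\begin{align*}
\tfrac{d}{dt}[h_j,a_t] &= \ri [H,[h_j,a_t]]+\ri [c_j-c_{j-1},a_t], \\
\tfrac{d}{dt}[c_j,a_t] &= \ri [H_j,[c_j,a_t]]+\ri \sum_{k=j-1}^{j+2}[c_j,[h_k,a_t]].
\end{align*}
In each line, the first term generates a group of isometries. So $f_j(t)=\|[h_j,a_t]\|$ and $g_j(t)=\|[c_j,a_t]\|$ satisfy
$$f_j(t) \leq f_j(0)+\int_0^t (g_j+g_{j-1}), \qquad g_j(t) \leq g_j(0)+\frac{\mu^2}{8}\int_0^t \sum_{k=j-1}^{j+2}f_k.$$
Hence $u=\max_j \max(\mu^{-j}f_j, 2\mu^{-j-1}g_j)$ satisfies $u(t) \leq u(0)+\int_0^t u$. As $f_j(0)=g_j(0)=0$ for $j \geq 2$, we have $u(0) \leq \kappa/\mu$. We conclude by Gronwall's lemma.
\end{proof}

For an inclusion of von Neumann algebras $A \subset B$, let $d_A(x)$ be the norm distance from $x \in B$ to $A$. It is the supremum of $|\omega(x)|$ over the contractive $\omega \in B_*$ that vanish on $A$, so it is a weak$^*$ lower semicontinuous seminorm. Moreover,
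\begin{equation} \label{leibniz}
d_A(x^*)=d_A(x), \qquad d_A(xy) \leq d_A(x)\|y\|+2\|x\|d_A(y).
\end{equation}

The second estimate says that we can average with respect to elements whose modular orbits stay close to $A$. The operator $\cL$ in the proof is a KMS-symmetric Lindblad generator \cite{FU07}. The idea that such generators can be written as rapidly convergent integrals over the modular flow, and so inherit its locality, comes from quantum Gibbs sampling \cite{CKG23}. The last step is a quantitative form of the argument on harmonic elements in \cite{Zh26}.

\begin{lem} \label{lindblad}
For every $k \geq 1$ and $\kappa,\eta>0$ there is a constant $C$ with the following property. Let $A \subset B$ be von Neumann algebras, $\rho$ a faithful normal state on $B$ with modular group $\sigma$, and $0<\varepsilon \leq 1$. Let $a_1,\dots,a_k \in B$ be contractions such that
$$\|\sigma_t(a_j)-a_j\| \leq \kappa|t| \quad \text{and} \quad d_A(\sigma_t(a_j)) \leq \varepsilon e^{|t|} \quad \text{for all } t \in \R.$$
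Then there are contractions $b_1,\dots,b_k \in B$ with $\|b_j-a_j\| \leq \eta$ and an $A$-inner UCP map $\Psi$ on $B$ such that
$$\rho\big(|[\Psi(x),b_j]|^2\big) \leq C\varepsilon \quad \text{for all } j \text{ and all contractions } x \in B.$$
\end{lem}
\begin{proof}
We write $C$ for various constants depending only on $k,\kappa,\eta$. Fix a Gaussian probability density $f$ with $\kappa\int |t|f(t)\,dt \leq \eta$. For $1 \leq j \leq k$, put
$$b_j=\int f(t)\sigma_t(a_j)\,dt, \qquad b_{k+j}=\sigma_{-\ri/2}(b_j^*),$$
and let $S=\sum_{j=1}^{2k} b_j^*b_j$. For $j \leq k$, the element $b_j$ is a contraction, $\|b_j-a_j\| \leq \eta$, and $\sigma_z(b_j)=\int f(t-z)\sigma_t(a_j)\,dt$ for $z \in \C$. By this formula and \eqref{leibniz}, every $b \in \{b_1,\dots,b_{2k},S\}$ is entire and satisfies
$$\|\sigma_z(b)\| \leq C \quad \text{and} \quad d_A(\sigma_z(b)) \leq C\varepsilon e^{|\mathrm{Re}\, z|} \quad \text{for } |\mathrm{Im}\, z| \leq 1.$$
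Define
$$K=\int \frac{\sigma_{t-\ri/4}(S)}{\cosh(2\pi t)}\,dt, \qquad \cL(x)=\sum_{j=1}^{2k} b_j^*xb_j-K^*x-xK.$$
Then $d_A(K) \leq C\varepsilon$ and $K=\sigma_{-\ri/2}(K^*)$. The Poisson formula for the strip $|\mathrm{Im}\, z| \leq 1/4$ gives $K+K^*=S$.

We claim that $\rho \circ \cL=0$. Identify $\rho$ with its density in $L^1(B)$. We have
$$b_{k+j}\rho^{1/2}=\rho^{1/2}b_j^*, \qquad b_j\rho^{1/2}=\rho^{1/2}b_{k+j}^*, \qquad K\rho^{1/2}=\rho^{1/2}K^*.$$
Thus $\sum_{j=1}^{2k} b_j\rho b_j^*=\rho^{1/2}S\rho^{1/2}=K\rho+\rho K^*$, which is the claim.

Choose $b_j', K'' \in A$ within $C\varepsilon$ of $b_j,K$, and put $K'=\frac12(\sum b_j'^*b_j'+K''-K''^*)$. Then $\|K'-K\| \leq C\varepsilon$ and $K'+K'^*=\sum b_j'^*b_j'$. For $\delta>0$, put $v=(1+\delta^2K'^*K')^{-1/2}$ and
$$\Theta(x)=v\Big( (1-\delta K')^*x(1-\delta K')+\delta\sum_{j=1}^{2k} b_j'^*xb_j' \Big)v.$$
This is an $A$-inner UCP map, and $\|\delta^{-1}(\Theta-\id)-\cL\| \leq C\varepsilon$ if $\delta$ is small enough. Fix such a $\delta$ and let $\Psi=\frac1l\sum_{i=0}^{l-1}\Theta^i$ with $l \geq 2/(\delta\varepsilon)$. Then $\Psi$ is $A$-inner and $\|\cL \circ \Psi\| \leq C\varepsilon$. Finally, $K+K^*=S$ implies that
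$$\sum_{j=1}^{2k} |[y,b_j]|^2=\cL(y^*y)-\cL(y)^*y-y^*\cL(y) \quad \text{for all } y \in B.$$
Take $y=\Psi(x)$ and apply $\rho$.
\end{proof}

Now let $\tr$ be a faithful normal semifinite trace on $B$. Let $X,Y$ be lower bounded self-adjoint operators affiliated with $B$ whose form sum $X \dotplus Y$ is densely defined. We use the Golden--Thompson inequality
\begin{equation} \label{GT}
\tr(e^{-(X \dotplus Y)}) \leq \tr(e^{-X/2}e^{-Y}e^{-X/2}).
\end{equation}
To see it in this generality, note that the operators $(e^{-X/2k}e^{-Y/k}e^{-X/2k})^k$ converge weakly to $e^{-(X \dotplus Y)}$ by Kato's product formula \cite{Ka78}. Their traces are bounded by the right hand side of \eqref{GT}, by the inequality $\tr((bab)^k) \leq \tr(b^ka^kb^k)$ for $a,b \in B_+$ \cite{Ko92}. It remains to use the lower semicontinuity of $\tr$.

The third estimate is a form of the Gibbs variational principle.

\begin{lem} \label{entropy}
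Let $H \geq 0$ be self-adjoint and affiliated with $B$, with $Z=\tr(e^{-H})<\infty$. Let $P \in B$ be a nonzero projection of finite trace. Put $\rho=Z^{-1}\tr(e^{-H}\,\cdot)$ and $\psi=\tr(P)^{-1}\tr(P\,\cdot)$. Then for all $\lambda>0$ and all $w \in B$ with $0 \leq w \leq 1$,
$$\lambda\psi(w) \leq \psi(H)+\log\frac{Z}{\tr(P)}+\log\big(1+e^\lambda\rho(w)\big).$$
\end{lem}
\begin{proof}
We may assume that $\psi(H)<\infty$. By Jensen's inequality and \eqref{GT},
$$\tr(P)e^{-\psi(H)+\lambda\psi(w)} \leq \tr(P)\psi(e^{-H+\lambda w}) \leq \tr(e^{-H+\lambda w}) \leq Z\rho(e^{\lambda w}).$$
We conclude with $e^{\lambda w} \leq 1+e^\lambda w$.
\end{proof}

\section{The weak relative Dixmier property}

Let $G$ be a connected Lie group of dimension $d \geq 1$. Fix a left invariant Riemannian metric and use its volume as left Haar measure. Let $|g|$ be the distance from $g$ to the identity $1_G$, and let $\Delta \geq 0$ be the Laplace--Beltrami operator, which commutes with left translations. For $0<r \leq 1$ and $m \geq 2$, put
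$$T=d\log(1+r^2\Delta), \qquad T_m=d\int_1^m \big(s^{-1}-(s+r^2\Delta)^{-1}\big)\,ds.$$
The operators $T_m$ are bounded and positive, they increase to $T$, and $T \leq dr^2\Delta$.

\begin{lem} \label{laplace}
With this notation, the following hold.
\begin{enumerate}[\rm (1)]
\item If $\mathcal{K}$ is a Hilbert space and $f : G \to \B(\mathcal{K})$ is bounded and $\ell$-Lipschitz, then $\|[T_m,f]\| \leq 4d^{3/2}\ell r$ on $L^2(G,\mathcal{K})$.
\item We have $\Tr(e^{-T/2}fe^{-T/2})=k_r\int_G f$ for all $f \in L^\infty(G)_+$, where $k_r \leq Cr^{-d}$ and $C$ does not depend on $r$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\Delta=\nabla^*\nabla$, where $\nabla=(X_1,\dots,X_d)$ is an orthonormal frame of left invariant vector fields. Each $X_i$ generates a group of right translations. Taking difference quotients, we see that $f$ and $f^*$ preserve the domain of $\nabla$, and that $[\nabla,f]$ and $[\nabla,f^*]$ have norm at most $\sqrt{d}\,\ell$. For $R=(s+r^2\Delta)^{-1}$, we have
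$$\langle [f,R]\xi,\zeta \rangle=r^2\langle [\nabla,f]R\xi,\nabla R\zeta \rangle-r^2\langle \nabla R\xi,[\nabla,f^*]R\zeta \rangle.$$
Since $\|R\| \leq s^{-1}$ and $\|r\nabla R\| \leq s^{-1/2}$, we get $\|[f,R]\| \leq 2\sqrt{d}\,\ell r s^{-3/2}$. Now integrate over $s$.

(2) By homogeneity, the heat kernel of $\Delta$ has a constant value $p_t$ on the diagonal. This value decreases with $t$ and is equivalent to $(4\pi t)^{-d/2}$ at $0$, so $p_t \leq C(1+t^{-d/2})$. As $e^{-T}=\Gamma(d)^{-1}\int_0^\infty t^{d-1}e^{-t}e^{-tr^2\Delta}\,dt$, the formula holds with $k_r=\Gamma(d)^{-1}\int_0^\infty t^{d-1}e^{-t}p_{tr^2}\,dt \leq Cr^{-d}$.
\end{proof}

The following lemma is the heart of the paper.

\begin{lem} \label{key}
Let $M$ be a von Neumann algebra with a faithful normal semifinite trace $\tau$, and let $N \subset M$ be a $\sigma$-finite subalgebra on which $\tau$ is semifinite. Let $\alpha$ be a continuous action on $N$ of a connected Lie group $G$ of dimension $d \geq 1$. Suppose that $\tau \circ \alpha_g=\chi(g)\tau$ on $N$ for a continuous homomorphism $\chi : G \to \R_+^*$. Then $\pi_\alpha(N) \subset M \ovt \B(L^2(G))$ has {\rm (I)}.
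\end{lem}
\begin{proof}
Write $\pi=\pi_\alpha$ and $\cM=M \ovt \B(L^2(G))$.

\emph{Step 1: reduction to an estimate.} The function $\chi$ and the volume of balls grow at most exponentially, so we can fix $c>0$ with $\int (1+\chi(g))e^{-c|g|}\,dg<\infty$. Take an injective $D_0 \in N_+$ of finite trace and put
$$D=\int_G e^{-c|g|}\alpha_g(D_0)\,dg.$$
After rescaling, $\|D\| \leq 1/2$. The element $D$ is injective, has finite trace, and satisfies $e^{-c|g|}D \leq \alpha_g(D) \leq e^{c|g|}D$. Call $a \in N$ \emph{$\ell$-Lipschitz} if $\|\alpha_g(a)-a\| \leq \ell|g|$ for all $g$, or equivalently if $\pi(a)$ is an $\ell$-Lipschitz function. Then $D$ is Lipschitz. The elements
$$U_m=-\log(D+1/m), \qquad m \geq 2,$$
are positive and increase with $m$. They are $c$-Lipschitz because the logarithm is operator monotone.

The Lipschitz elements form a $*$-algebra. It is weak$^*$ dense, since it contains $\int f(g)\alpha_g(a)\,dg$ for $f \in C_c^\infty(G)$ and $a \in N$. So $N_0=\{DaD \mid a \text{ Lipschitz}\}$ is a weak$^*$ dense subspace of $N$ made of Lipschitz elements. As $\|U_mD\| \leq 1$, we have $\sup_m\|[U_m,a]\|<\infty$ for all $a \in N_0$.

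Fix contractions $a_1,\dots,a_k \in N_0$, say $\ell$-Lipschitz. Fix a nonzero projection $p=1_{[\delta,1]}(D)$ with $\delta>0$, and the projection $Q$ onto a nonzero finite dimensional subspace of $C_c^\infty(G)$. Let $\psi_0$ be the state on $\cM$ whose density is proportional to $p \otimes Q$, and write $\|x\|_{\psi_0}=\psi_0(x^*x)^{1/2}$. For each $\eta>0$, we will find $\Phi \in \cI(\pi(N),\cM)$ such that
\begin{equation} \label{goal}
\|[\Phi(x),\pi(a_i)]\|_{\psi_0} \leq (3+2\ell)\eta \quad \text{for all } i \text{ and all contractions } x \in \cM.
\end{equation}
This suffices. Indeed, a cluster point as $\eta \to 0$ satisfies $[\Phi(x),\pi(a_i)](p \otimes Q)=0$. A further cluster point, as the set $\{a_i\}$ and the projections $p$ and $Q$ increase, has range in $\pi(N)' \cap \cM$.

So fix $\eta>0$ and an integer $n \geq 2$ with $8d/(n-1) \leq \eta^2$. From now on, $r>0$ is small and $C$ denotes various constants that may depend on all the data fixed so far, but not on $r$, $m$ or $x$.

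\emph{Step 2: the Gibbs state.} Put
$$A=\pi(N) \ovt \B(L^2(G^{n-1})) \ \subset \ B=\cM \ovt \B(L^2(G^{n-1})),$$
and equip $B=M \ovt \B(L^2(G^n))$ with $\tr=\tau \otimes \Tr$. Let $s \in G$ be the variable of $\cM$ and let $y_1,\dots,y_{n-1}$ be the new variables. We also use the coordinates
$$z_1=sy_1, \quad \dots, \quad z_{n-1}=sy_{n-1}, \quad z_n=s,$$
and we put $z_{n+1}=1_G$. This change of coordinates is smooth and preserves the Haar measure of $G^n$. For $a \in N$, let $\tilde a \in B$ be the function $\alpha_{z_1}(a)=\alpha_s(\alpha_{y_1}(a))$. It is the element $(\pi \otimes \id)(\pi(a))$ in the variables $s,y_1$, so $\tilde a \in A$.

For $m \geq 2$, define positive elements $h_0,\dots,h_{2n}$ of $B$ by $h_0=\widetilde{U}_m$ and
$$h_{2j-1}=T_m \text{ acting in the variable } z_j, \qquad h_{2j}=\min(m,c|z_{j+1}^{-1}z_j|)$$
for $1 \leq j \leq n$. If $j<n$, then $h_{2j}$ is a function of $y_1,\dots,y_{n-1}$ alone, and $h_{2j-1}$ is also $T_m$ acting in the variable $y_j$, because $T_m$ commutes with left translations. Hence
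\begin{equation} \label{inA}
h_0,\dots,h_{2n-2} \in A.
\end{equation}

The sum $H_m=\sum_j h_j$ increases with $m$, and so do its odd and even parts. We have $h_0 \leq U_m \otimes 1+c|z_1|$. So the quadratic forms of the $H_m$ stay bounded on each vector $\zeta \otimes \xi$ with $\xi \in C_c^\infty(G^n)$ and $\zeta$ in the range of $1_{[t,1]}(D)$ for some $t>0$. These vectors are total. By the monotone convergence theorem for forms \cite{Si78}, the three sequences converge in the strong resolvent sense to the positive self-adjoint operators $H$, $H_{\rm odd}$, $H_{\rm even}$ given by the limit forms. These are affiliated with $B$, we have $H=H_{\rm odd} \dotplus H_{\rm even}$, and in the coordinates $z$,
$$e^{-H_{\rm odd}}=1 \otimes (e^{-T})^{\otimes n}, \qquad e^{-H_{\rm even}}=\alpha_{z_1}(D)\prod_{j=1}^n e^{-c|z_{j+1}^{-1}z_j|}.$$
Apply \eqref{GT} and Lemma \ref{laplace}(2), and integrate in the variables $g_j=z_{j+1}^{-1}z_j$, for which $z_1=g_n \cdots g_1$. This gives
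\begin{equation} \label{partition}
Z:=\tr(e^{-H}) \leq k_r^n\,\tau(D)\Big(\int_G \chi(g)e^{-c|g|}\,dg\Big)^n \leq Cr^{-nd}.
\end{equation}
So $\rho=Z^{-1}\tr(e^{-H}\,\cdot)$ is a faithful normal state on $B$, with modular group $\sigma_t=\Ad(e^{-\ri tH})$.

\emph{Step 3: averaging in the Gibbs state.} We have $[h_i,h_j]=0$ for $|i-j| \geq 2$. The even terms are $c$-Lipschitz in each variable $z_j$, so $\|[h_j,h_{j+1}]\| \leq 4d^{3/2}cr$ by Lemma \ref{laplace}(1). Let $a$ be one of the $a_i$. Then $\tilde a$ commutes with $h_j$ for $j \geq 2$, while $\|[h_0,\tilde a]\|=\|[U_m,a]\| \leq C$ and $\|[h_1,\tilde a]\| \leq 4d^{3/2}\ell r$. For small $r$, Lemma \ref{LR} applies with $\mu^2=64d^{3/2}cr$ and gives
$$\|[h_{2n-1}+h_{2n},e^{-\ri tH_m}\tilde ae^{\ri tH_m}]\| \leq Cr^{n-1}e^{|t|}.$$
Put $H_m'=H_m-h_{2n-1}-h_{2n}$. Differentiating $\Ad(e^{\ri tH_m'}e^{-\ri tH_m})(\tilde a)$ in $t$, we obtain
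$$\|e^{-\ri tH_m}\tilde ae^{\ri tH_m}-e^{-\ri tH_m'}\tilde ae^{\ri tH_m'}\| \leq Cr^{n-1}e^{|t|}.$$
The second operator belongs to $A$ by \eqref{inA}. We also have $\|[H_m,\tilde a]\| \leq C$. Let $m \to \infty$. Since $e^{\ri tH_m} \to e^{\ri tH}$ strongly, lower semicontinuity gives
$$d_A(\sigma_t(\tilde a)) \leq Cr^{n-1}e^{|t|} \quad \text{and} \quad \|\sigma_t(\tilde a)-\tilde a\| \leq C|t|.$$
By Lemma \ref{lindblad}, there are contractions $b_i \in B$ with $\|b_i-\tilde a_i\| \leq \eta$ and an $A$-inner UCP map $\Psi$ such that
\begin{equation} \label{gibbs average}
\rho\big(|[\Psi(x),b_i]|^2\big) \leq Cr^{n-1} \quad \text{for all contractions } x \in B.
\end{equation}

\emph{Step 4: passing to a product state.} For small $r$, the ball $\{|g| \leq \eta\}$ contains at least $C^{-1}r^{-d}$ disjoint balls of radius $r$. Normalize the function $g \mapsto \max(r-|g|,0)$ in $L^2(G)$ and translate it on the left to each of these balls. We get an orthonormal family of Lipschitz functions $\xi$ with $\|\nabla\xi\|_2 \leq C/r$. Let $Q_r$ be the projection onto its span. In the coordinates $(s,y)$, define
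$$P=p \otimes Q \otimes Q_r^{\otimes(n-1)}, \qquad \psi=\tr(P)^{-1}\tr(P\,\cdot).$$
Then $\tr(P) \geq C^{-1}r^{-(n-1)d}$, so \eqref{partition} gives $Z/\tr(P) \leq Cr^{-d}$.

We claim that $\psi(H)=\sup_m\psi(H_m) \leq C$. The range of $Q \otimes Q_r^{\otimes(n-1)}$ has an orthonormal basis of functions that are supported in a fixed compact subset of $G^n$ and whose gradients have $L^2$-norm at most $C/r$. The same is true in the coordinates $z$, because the change of coordinates and its inverse have bounded derivatives on compact sets. Since $T_m \leq dr^2\Delta$, we get $\psi(h_{2j-1}) \leq C$ for $1 \leq j \leq n$. The condition on the supports gives $\psi(h_{2j}) \leq C$. Finally, $\psi(h_0) \leq C$ because $h_0 \leq U_m \otimes 1+c|z_1|$ and $pU_m \leq \log(1/\delta)$. This proves the claim.

For a contraction $x \in B$, apply Lemma \ref{entropy} with $w=\frac14|[\Psi(x),b_i]|^2$ and $\lambda=(n-1)\log(1/r)$. By \eqref{gibbs average}, we have $e^\lambda\rho(w) \leq C$, so
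$$(n-1)\log(1/r)\,\psi(w) \leq d\log(1/r)+C.$$
Now fix $r$ so small that the right hand side is at most $2d\log(1/r)$. Then
\begin{equation} \label{product average}
\psi\big(|[\Psi(x),b_i]|^2\big) \leq \frac{8d}{n-1} \leq \eta^2 \quad \text{for all contractions } x \in B.
\end{equation}

\emph{Step 5: conclusion.} We have $\psi=\psi_0 \otimes \omega$, where $\omega$ is a normal state on $\B(L^2(G^{n-1}))$. Put $\mathcal{E}=\id \otimes \omega : B \to \cM$ and $\Phi(x)=\mathcal{E}(\Psi(x \otimes 1))$. Writing the coefficients of $\Psi$ as matrices over $\pi(N)$, we see that $\Phi \in \cI(\pi(N),\cM)$.

Let $x \in \cM$ be a contraction and put $x'=\Psi(x \otimes 1)$. Then
$$[\Phi(x),\pi(a_i)]=\mathcal{E}([x',b_i])+\mathcal{E}([x',\tilde a_i-b_i])+\mathcal{E}([x',\pi(a_i) \otimes 1-\tilde a_i]).$$
The first term has $\|\cdot\|_{\psi_0}$-norm at most $\eta$, by \eqref{product average} and the Kadison--Schwarz inequality. The second has norm at most $2\eta$. For the third, let $q$ be the indicator function of $\{|y_1| \leq \eta\}$. Then $\mathcal{E}=\mathcal{E}(q \cdot q)$, and $q$ commutes with $\pi(a_i) \otimes 1-\tilde a_i=\alpha_s(a_i-\alpha_{y_1}(a_i))$. This function has norm at most $\ell\eta$ on the support of $q$, so the third term has norm at most $2\ell\eta$. This proves \eqref{goal}.
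\end{proof}

It remains to remove the assumptions on the algebras and on the group.

\begin{proof}[Proof of the main theorem]
By Theorem \ref{unitaries} and Lemma \ref{permanence}(1), it is enough to show that $\pi_\alpha(N) \subset M \ovt \B(L^2(G))$ has (I). Let $E : M \to N$ be a faithful normal conditional expectation.

\emph{Case 1: $G$ is a connected Lie group, possibly trivial, and $N$ is $\sigma$-finite.} Fix a faithful normal state $\varphi$ on $N$. Put $\widehat M=M \ovt \B(L^2(\R))$ and $\widehat N=N \ovt \B(L^2(\R))$. Realize the core $c(M) \subset \widehat M$ as the algebra generated by the translations and the functions $t \mapsto \sigma_{-t}^{\varphi \circ E}(x)$ for $x \in M$. It contains $c(N) \subset \widehat N$, which is $\sigma$-finite. The canonical trace $\tau$ and the dual action $\theta$ of $c(M)$ restrict to those of $c(N)$, and $\tau \circ \theta_t=e^{-t}\tau$.

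The action $\alpha$ has a canonical extension $\tilde\alpha$ to $c(N)$, which preserves $\tau$ and commutes with $\theta$ \cite[Section 12]{HS90}. Checking on generators, we have
$$\tilde\alpha_g=\Ad(v_g) \circ (\alpha_g \otimes \id)|_{c(N)}, \quad \text{where} \quad v_g(t)=[D(\varphi \circ \alpha_g^{-1}):D\varphi]_{-t}^*.$$
Since $g \mapsto \varphi \circ \alpha_g^{-1}$ is norm continuous, $g \mapsto v_g \in \cU(\widehat N)$ is strongly continuous. So $\tilde\alpha$ is continuous and $v=(v_g)$ is a unitary of $\widehat N \ovt L^\infty(G)$. Lemma \ref{key} applies to $c(N) \subset c(M)$ and to the action $\beta_{(t,g)}=\theta_{-t} \circ \tilde\alpha_g$ of $\R \times G$.

By Takesaki duality \cite[Theorem X.2.3]{Ta03}, there is a normal unital embedding $\iota : \widehat M \to c(M) \ovt \B(L^2(\R))$ that sends each $x \in c(M)$ to the function $t \mapsto \theta_{-t}(x)$. The embedding
$$(\iota \otimes \id) \circ \Ad(v) : \widehat M \ovt \B(L^2(G)) \to c(M) \ovt \B(L^2(\R \times G))$$
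sends $\pi_{\alpha \otimes \id}(x)$ to $\pi_\beta(x)$ for $x \in c(N)$. By Lemmas \ref{key} and \ref{permanence}(1), the inclusion $\pi_{\alpha \otimes \id}(c(N)) \subset \widehat M \ovt \B(L^2(G))$ has (I).

The algebra $\widehat N$ is generated by $c(N)$ and the multiplication operators by characters of $\R$, which normalize $c(N)$. By Lemma \ref{permanence}(3), the inclusion $\pi_{\alpha \otimes \id}(\widehat N) \subset \widehat M \ovt \B(L^2(G))$ has (I). We conclude by cutting with a minimal projection of $\B(L^2(\R))$.

\emph{Case 2: $G$ is a connected Lie group and $N$ is arbitrary.} Let $\nu$ be a probability measure on $G$ with full support. For a normal state $\varphi$ on $N$, the support of $\int \varphi \circ \alpha_g\,d\nu(g)$ is the smallest invariant projection above the support of $\varphi$. Hence the $\sigma$-finite invariant projections $e \in N$ increase to $1$. For such an $e$, identified with $\pi_\alpha(e)=e \otimes 1$, let $\Phi_e$ be the map given by Case 1 for $eNe \subset eMe$. The map $x \mapsto \Phi_e(exe)+(1-e)x(1-e)$ shows that $\pi_\alpha(eNe \oplus \C(1-e))$ has (I) in $M \ovt \B(L^2(G))$. Now apply Lemma \ref{permanence}(2).

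\emph{Case 3: the general case.} By the Gleason--Yamabe theorem \cite{MZ55}, $G$ has an open subgroup $G_0$ in which every neighborhood of the identity contains a compact normal subgroup $K$ such that $G_0/K$ is a Lie group. These subgroups $K$ are stable under finite intersections, so the fixed point algebras $N^K$ form an increasing net that generates $N$. By Lemma \ref{permanence}(2), it suffices to fix $K$ and prove (I) for $\pi_\alpha(N^K) \subset M \ovt \B(L^2(G))$.

Let $L$ be the identity component of $G_0/K$ and let $G_1$ be its preimage, which is open in $G$. Then $\alpha$ induces a continuous action of $L$ on $N^K$. Since $L^\infty(G)$ commutes with $\pi_\alpha(N)$, Lemma \ref{permanence}(2) allows us to replace $L^2(G)$ by $L^2(g_1G_1 \sqcup \dots \sqcup g_kG_1)$. The inclusion then becomes the embedding
$$N^K \to \mathbf{M}_k(M) \ovt L^\infty(L) \subset \mathbf{M}_k(M) \ovt \B(L^2(G_1))$$
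that sends $a$ to $s \mapsto \jmath(\alpha_s(a))$, where $\jmath(a)=\mathrm{diag}(\alpha_{g_1}(a),\dots,\alpha_{g_k}(a))$. If $E_K : N \to N^K$ is the average over $K$, then
$$x \mapsto \jmath\Big(\frac1k\sum_{i=1}^k E_K\big(\alpha_{g_i}^{-1}(E(x_{ii}))\big)\Big)$$
is a faithful normal conditional expectation of $\mathbf{M}_k(M)$ onto $\jmath(N^K)$.

The normal $L^\infty(L)$-module $L^2(G_1)$ is a direct sum of cyclic modules, each of which embeds in $L^2(L)$. By Lemma \ref{permanence}(2) and (1), we may therefore replace $L^2(G_1)$ by $\C^l \otimes L^2(L)$ with $l$ finite. This is Case 2 for the action of $L$ on $\jmath(N^K) \otimes 1 \subset \mathbf{M}_k(M) \otimes \mathbf{M}_l(\C)$.
\end{proof}

\section{Strictly outer actions}

We first recall a known consequence of crossed product duality, with a proof.

\begin{lem} \label{commutant}
Let $\alpha$ be a strictly outer continuous action of a locally compact group $G$ on a factor $N$. Then $\pi_\alpha(N)' \cap (N \ovt \B(L^2(G)))=1 \otimes L^\infty(G)$.
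\end{lem}
\begin{proof}
Let $S$ be this relative commutant. It contains $L^\infty(G)$. Put $\gamma_g=\alpha_g \otimes \Ad(\lambda_g)$, where $\lambda$ is the left regular representation. The fixed point algebra of $\gamma$ is $N \rtimes_\alpha G$ by the commutation theorem for crossed products \cite[Section X.1]{Ta03}. So $\gamma$ preserves $S$ and $S^\gamma=\C$.

Let $y=kxk$ with $x \in S$ and $k \in C_c(G)$. For $f \in C_c(G)$, the function $\int \gamma_g(|f|^2)\,dg$ is a finite constant. By Cauchy--Schwarz, $\int \gamma_g(fy)\,dg$ therefore converges weakly, and its value lies in $S^\gamma=\C$.

For $F \in C_c(G \times G)$, put $F_g(z)=F(z,g^{-1}z)$ and $J(F)=\int F_g\gamma_g(y)\,dg$. The integrand vanishes outside a compact set that depends only on the support of $F$. We have $J(f_1 \otimes f_2)=f_1\int \gamma_g(f_2y)\,dg \in L^\infty(G)$, so $J(F) \in L^\infty(G)$ for all $F$ by the Stone--Weierstrass theorem. Take $F(z,z')=f(zz'^{-1})k'(z')$, where $f,k' \in C_c(G)$ and $k'k=k$. We get $\int f(g)\gamma_g(y)\,dg \in L^\infty(G)$. Letting $f$ run through an approximate identity gives $y \in L^\infty(G)$, and letting $k \nearrow 1$ gives $x \in L^\infty(G)$.
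\end{proof}

The strategy of deducing triviality of a bicentralizer from a Dixmier property is Haagerup's \cite{Ha87}. Here we obtain almost invariant vectors by taking the square root of an averaged density. A random sum then turns them into bounded elements, playing the role of the ultrapower implementation of binormal states in \cite{Ma25}.

\begin{proof}[Proof of the corollary]
Let $\tau$ be the trace of $N$ and let $x \in N$ satisfy $\tau(x)=0$ and $\|x\|_2=1$. We show that $x \notin \mathrm{B}(N,\alpha)$. Amplifications of $N$ carry the trace $\tr=\tau \otimes \Tr$, and $\alpha$ acts entrywise on matrices.

Fix a compact neighborhood $K$ of the identity and $0<\varepsilon \leq (2\|x\|)^{-1}$. By amenability, there is a probability density $f \in C_c(G)$ with $\|\lambda_gf-f\|_1 \leq \varepsilon^2$ for all $g \in K^2$. Let $e$ be the rank one projection onto $f^{1/2}$. By Lemma \ref{commutant}, the functional $\tr((x \otimes e)\,\cdot)$ vanishes on the relative commutant of $\pi_\alpha(N)$ in $N \ovt \B(L^2(G))$. We have shown that this inclusion has (I). By Theorem \ref{unitaries}, there are $u_1,\dots,u_k \in \cU(N)$ and weights $t_i \geq 0$ with sum $1$ such that
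$$\Big\| \sum_i t_i\,\pi_\alpha(u_i)^*(x \otimes e)\pi_\alpha(u_i) \Big\|_1 \leq \varepsilon.$$
This sum equals $V^*(x \otimes 1)V$, where $V \in N \ovt \B(L^2(G),\C^k)$ has rows $t_i^{1/2}(1 \otimes \langle \,\cdot\,,f^{1/2}\rangle)\pi_\alpha(u_i)$. Put $b=(VV^*)^{1/2} \in \mathbf{M}_k(N)$. The polar decomposition of $V$ gives $\|b(x \otimes 1)b\|_1 \leq \varepsilon$. Moreover,
$$b^2=\int_G f(g)\alpha_g(p)\,dg, \quad \text{where} \quad p=\big((t_it_j)^{1/2}u_iu_j^*\big)_{i,j}$$
is a projection with $\sum_i p_{ii}=1$. So the entries of $b$ satisfy $\sum b_{ij}b_{ij}^*=\sum b_{ij}^*b_{ij}=1$, and
$$\sum_{i,j}\|[x,b_{ij}]\|_2^2=2-2\,\mathrm{Re}\,\tr\big((x^* \otimes 1)b(x \otimes 1)b\big) \geq 2-2\varepsilon\|x\| \geq 1.$$
By the Powers--St\o rmer inequality, for $g \in K^2$ we also have
$$\sum_{i,j}\|\alpha_g(b_{ij})-b_{ij}\|_2^2 \leq \|\alpha_g(b^2)-b^2\|_1 \leq \|\lambda_gf-f\|_1 \leq \varepsilon^2.$$

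Put $w=\sum \epsilon_{ij}b_{ij}$ and $R=10\|x\|$. Let $w'$ be the point of the closed convex set $\{a \in N \mid \|a\| \leq R\} \subset L^2(N)$ nearest to $w$. Lemma \ref{fourth} gives $\E\|w-w'\|_2^2 \leq 5R^{-2}$. As $\E\|[x,w]\|_2^2 \geq 1$, it follows that $\E\|[x,w']\|_2^2 \geq 1/4$. Since $\|[x,w']\|_2 \leq 2R$, the event $\|[x,w']\|_2^2 \geq 1/8$ has probability at least $1/(32R^2)$.

The nearest point map is $1$-Lipschitz and commutes with $\alpha$. So $\ell(g)=\|\alpha_g(w')-w'\|_2$ satisfies $\E\,\ell(g) \leq \varepsilon$ for $g \in K^2$. Integrating the inequality $\ell(g) \leq \ell(gh)+\ell(h)$ over $h \in K$, we obtain
$$\E\sup_{g \in K}\ell(g) \leq \frac{2}{\mathrm{vol}(K)}\int_{K^2}\E\,\ell(h)\,dh \leq 2\varepsilon\,\frac{\mathrm{vol}(K^2)}{\mathrm{vol}(K)}.$$
Here $\varepsilon$ is arbitrarily small, while $R$ depends only on $x$. By Markov's inequality, for every $K$ and every $\delta>0$ there is thus $w' \in N$ with
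$$\|w'\| \leq R, \qquad \sup_{g \in K}\|\alpha_g(w')-w'\|_2 \leq \delta, \qquad \|[x,w']\|_2^2 \geq 1/8.$$
Therefore $x \notin \mathrm{B}(N,\alpha)$.
\end{proof}

\begin{rem}
When $G$ is amenable, Lemma \ref{permanence}(3) shows that the main theorem also holds with $N \rtimes_\alpha G$ in place of $\pi_\alpha(N)$. On the other hand, the regular covariant representation cannot be replaced by an arbitrary one, even for $G=\mathbf{Z}$. If $\alpha$ is an ergodic automorphism of a nonamenable $\II_1$ factor $N$, such as the free shift of $L(\mathbf{F}_\infty)$, then $N$ and the unitary implementing $\alpha$ on $L^2(N)$ generate $\B(L^2(N))$. The weak relative Dixmier property fails for this inclusion.
\end{rem}

\begin{thebibliography}{PHKM10}

\bibitem[CKG23]{CKG23} C.-F. Chen, M. J. Kastoryano, A. Gily\'en, \emph{An efficient and exact noncommutative quantum Gibbs sampler}. arXiv:2311.09207.

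\bibitem[Co76]{Co76} A. Connes, \emph{Classification of injective factors}. Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem[FU07]{FU07} F. Fagnola, V. Umanit\`a, \emph{Generators of detailed balance quantum Markov semigroups}. Infin. Dimens. Anal. Quantum Probab. Relat. Top. \textbf{10} (2007), 335--363.

\bibitem[Ha87]{Ha87} U. Haagerup, \emph{Connes' bicentralizer problem and uniqueness of the injective factor of type $\III_1$}. Acta Math. \textbf{158} (1987), 95--148.

\bibitem[HMu07]{HMu07} U. Haagerup, M. Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}. J. Funct. Anal. \textbf{250} (2007), 588--624.

\bibitem[HS90]{HS90} U. Haagerup, E. St\o rmer, \emph{Equivalence of normal states on von Neumann algebras and the flow of weights}. Adv. Math. \textbf{83} (1990), 180--262.

\bibitem[HM26]{HM26} C. Houdayer, A. Marrakchi, \emph{The classification of flows on $\II_1$ factors and Connes' bicentralizer problem}. arXiv:2609.11462.

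\bibitem[Is25]{Is25} Y. Isono, \emph{Weak relative Dixmier property and Popa's intertwining technique for type $\III$ subfactors}. arXiv:2508.17592.

\bibitem[Ka78]{Ka78} T. Kato, \emph{Trotter's product formula for an arbitrary pair of self-adjoint contraction semigroups}. In: Topics in functional analysis, Academic Press, 1978, 185--195.

\bibitem[Ko92]{Ko92} H. Kosaki, \emph{An inequality of Araki--Lieb--Thirring (von Neumann algebra case)}. Proc. Amer. Math. Soc. \textbf{114} (1992), 477--481.

\bibitem[Ma19]{Ma19} A. Marrakchi, \emph{On the weak relative Dixmier property}. Proc. Lond. Math. Soc. \textbf{122} (2021), 118--123. arXiv:1907.00615.

\bibitem[Ma25]{Ma25} A. Marrakchi, \emph{Kadison's problem for type $\III$ subfactors and the bicentralizer conjecture}. Invent. Math. \textbf{239} (2025), 79--163.

\bibitem[MZ55]{MZ55} D. Montgomery, L. Zippin, \emph{Topological transformation groups}. Interscience, 1955.

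\bibitem[Ni26]{Ni26} T. Nishihara, \emph{Group actions on von Neumann algebras with compact open subgroups}. arXiv:2608.27827.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Expected amenable subalgebras preserving core commutants}. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Po99]{Po99} S. Popa, \emph{The relative Dixmier property for inclusions of von Neumann algebras of finite index}. Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999), 743--767.

\bibitem[PSV20]{PSV20} S. Popa, D. Shlyakhtenko, S. Vaes, \emph{Classification of regular subalgebras of the hyperfinite $\II_1$ factor}. J. Math. Pures Appl. \textbf{140} (2020), 280--308.

\bibitem[PHKM10]{PHKM10} I. Pr\'emont-Schwarz, A. Hamma, I. Klich, F. Markopoulou-Kalamara, \emph{Lieb--Robinson bounds for commutator-bounded operators}. Phys. Rev. A \textbf{81} (2010), 040102. arXiv:0912.4544.

\bibitem[Sc63]{Sc63} J. Schwartz, \emph{Two finite, non-hyperfinite, non-isomorphic factors}. Comm. Pure Appl. Math. \textbf{16} (1963), 19--26.

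\bibitem[Si78]{Si78} B. Simon, \emph{A canonical decomposition for quadratic forms with applications to monotone convergence theorems}. J. Funct. Anal. \textbf{28} (1978), 377--385.

\bibitem[Ta03]{Ta03} M. Takesaki, \emph{Theory of operator algebras II}. Springer, 2003.

\bibitem[Zh26]{Zh26} S. Zhou, \emph{A Poisson boundary solution to Connes' bicentralizer conjecture and Kadison's problem on MASA}. arXiv:2611.24787.

\end{thebibliography}

\end{document}
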